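# Quantum periods, E-functions, and the integrality of mirror maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** For an arbitrary Fano manifold, we bound the denominators of the genus zero descendant Gromov–Witten invariants with one or two insertions. It follows that the quantum differential equation is solved by E-functions in the sense of Siegel. We also show that the regularized quantum period, and the mirror map of the anticanonical Calabi–Yau hypersurface, have integer coefficients.

## 1. Introduction

### 1.1. Background

Let $M$ be a smooth complex Fano variety of dimension $n\ge 2$, and $c=c_1(M)$. For a curve class $\beta$, write $d_\beta=c\cdot\beta$. The genus zero two-point descendant invariants define endomorphisms $S_\beta$ of $H^*(M;\mathbb Q)$, depending on a variable $z$:
$$S_0=\mathrm{id},\qquad (S_\beta\alpha,\alpha')=\sum_{k\ge0}z^{-k-1}\langle\alpha,\alpha'\psi^k\rangle_\beta . \tag{1.1.1}$$
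Put $S(x)=\sum_\beta x^{d_\beta}S_\beta|_{z=1}$. Then $x^cS(x)$ is a fundamental solution of the quantum differential equation. Solving that equation recursively shows that the coefficient of $x^d$ has denominator dividing $(d!)^{2n+1}$.

Mirror symmetry predicts something much stronger. After multiplying the $d$-th coefficient by $d!$, one should get solutions of a Picard–Fuchs equation (see e.g. [CCGGK]). Such solutions are G-functions, so their denominators grow only exponentially. In other words, the entries of $S(x)$ should be E-functions. One can check this when there is an explicit formula, as for toric varieties. To my knowledge, it has been open in general.

Two related integrality problems have received more attention. The first concerns a single entry, the regularized quantum period. Its coefficients are known to be integers if $M$ contains a monotone Lagrangian torus [Ton], or carries a suitable log Calabi–Yau structure [Man, Joh]. The second is the integrality of mirror maps. This has been proved for large hypergeometric and toric families, by $p$-adic methods [LY, KR, Del] and by homological mirror symmetry [GHHPS].

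Part of our motivation is the work of Pomerleano and Seidel [PS1]. Given a smooth anticanonical divisor $D\subset M$, they construct an enlargement of the quantum connection which is defined over $\mathbb Z$. Its additional generators come from thimbles with prescribed order of tangency to $D$. Their comparison map is invertible because its lowest energy part is. In [PS2], this enlargement serves as a model for the Fourier–Laplace transform of the quantum connection, which is the operation that inserts the factors $d!$.

### 1.2. Results

We allow any Fano manifold, including those without a smooth anticanonical divisor. Write $\ell_d=\mathrm{lcm}(1,\dots,d)$.

**Theorem 1.2.1.** *Let $\alpha,\alpha'$ be integral cohomology classes, with $\alpha'\in H^{2n-j}(M)$. For every $\beta\neq0$, with $d=d_\beta$, and every $k\ge 0$,*
$$d!\,\ell_d^{\lfloor j/2\rfloor}\,\langle\alpha,\alpha'\psi^k\rangle_\beta\in\mathbb Z[1/n!],\qquad\quad d!\,\ell_d^{\lfloor j/2\rfloor}\,\langle\alpha'\psi^k\rangle_\beta\in\mathbb Z. \tag{1.2.1}$$

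In particular, for every prime $p>n$, the series $S(x)$ converges on the $p$-adic disc $|x|<p^{-1/(p-1)}$, as the exponential does.

Recall that $\sum a_dx^d/d!$, with coefficients in a number field, is an *E-function* if two conditions hold. It satisfies a linear differential equation over $\overline{\mathbb Q}(x)$. Moreover, the conjugates of $a_d$, and a common denominator of $a_0,\dots,a_d$, are bounded by $C^{d+1}$ for some $C$. In that case $\sum a_dx^d$ is a G-function.

**Corollary 1.2.2.** *For any homomorphism $\chi:H_2(M;\mathbb Z)/\mathrm{torsion}\to\overline{\mathbb Q}^{\,*}$, all entries of*
$$S_\chi(x)=\sum_\beta\chi(\beta)\,x^{d_\beta}S_\beta|_{z=1}$$
*are E-functions.*

The arithmetic theory of such functions [And] therefore applies to all Fano manifolds. For instance, the differential system satisfied by $S_\chi$ has no finite singularity other than $0$. By the Siegel–Shidlovskii theorem [Shi], for every algebraic $x_0\ne0$, the entries of $S_\chi(x_0)$ have the same transcendence degree over $\mathbb Q$ as the entries of $S_\chi(x)$ have over $\overline{\mathbb Q}(x)$.

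The regularized quantum period is $1+\sum_{d\ge 2}a_dx^d$, where $a_d=d!\sum_{d_\beta=d}\langle \mathrm{pt}\,\psi^{d-2}\rangle_\beta$. We set $a_1=0$.

**Corollary 1.2.3.** *The $a_d$ are integers. For every prime $p$ and all $m,k\geq 1$, they satisfy $a_{mp^k}\equiv a_{mp^{k-1}} \pmod{p^k}$.*

To state the last result, introduce Novikov variables $q^\beta$ and set
$$\hat S=\sum_\beta q^\beta\prod_{k=1}^{d_\beta}(c+kz)\,S_\beta,\qquad \hat S(1)=I_0+I_1z^{-1}+\cdots \tag{1.2.2}$$
Here $I_0$ is a scalar series, and $I_1$ has coefficients in $H^2(M;\mathbb Q)$. If $M$ has a smooth anticanonical hypersurface, then $\hat S(1)$ is its $I$-function, and $q^\gamma\mapsto q^\gamma\exp(\langle I_1,\gamma\rangle/I_0)$ is its mirror map [CG].

**Theorem 1.2.4.** *Let $r$ be the Fano index of $M$. For every $\gamma\in H_2(M;\mathbb Z)$,*
$$\exp\big(\langle I_1,\gamma\rangle/rI_0\big)\in\mathbb Z[[q]].$$
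*In particular, the mirror map has integer coefficients.*

The proofs use a divisor which always exists, namely the section at infinity in the compactified canonical bundle of $M$. Counting curves by their order of contact with that divisor gives a map with controlled denominators. Its lowest energy part, coming from covers of the fibres, is invertible. This compares $\hat S$ with a connection that is integral and strictly triangular, and for which denominators are easy to bound. The use of contact orders and of a lowest energy part resembles [PS1], though we work in Gromov–Witten theory rather than Floer theory. The main outside inputs are Brown's mirror theorem [Bro] and, for Theorem 1.2.4, the genus zero Gopakumar–Vafa integrality theorem of Ionel and Parker [IP].

**Remark 1.2.5.** Over $\mathbb C$, the relation between the Fourier–Laplace transform of the quantum connection and the canonical bundle is due to Iritani, Mann and Mignon [IMM]. The new point here is its integrality. The enumerative meaning of the series $h$ in Section 3.2 was found in the toric case by Chan, Lau and Tseng [CLT]; see also [You]. For del Pezzo surfaces, product formulae like (5.2.1) appear in [Sti]. Thimbles with tangency constraints were studied before [PS1], for instance in [GP].

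**Remark 1.2.6.** The arithmetic of the quantum connection has also been studied by reduction mod $p$ [Che, PS3]. Those results apply to monotone symplectic manifolds, but concern the connection modulo a prime, whereas Theorem 1.2.1 involves all powers of that prime. The overconvergent Frobenius structure conjectured in [BPS] is a finer property, which we do not establish. We also do not prove that the regularized equation is of geometric origin, or treat non-algebraic $M$.

Section 2 sets up the geometry and recalls the mirror theorem. Section 3 contains the main argument, involving tangency constraints. Section 4 derives Theorem 1.2.1 and its corollaries, and Section 5 deals with the mirror map.

## 2. The compactified canonical bundle

This section collects the facts we need from Gromov–Witten theory, and puts the mirror theorem into a suitable form.

### 2.1. Gromov–Witten basics

Cohomology has rational coefficients, and curve classes are taken modulo torsion. A class is *integral* if it comes from integral cohomology. By Poincaré duality, this is equivalent to having integer pairing with all integral classes. The *weight* of a class is half its cohomological degree, and $z$ has weight $1$. Odd classes are allowed, with the usual sign conventions.

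For a smooth projective variety $V$ and a curve class $A$, define $S^V_A$ as in (1.1.1). This operator is homogeneous of weight $-c_1(V)\cdot A$. For $A\neq0$ it is $O(z^{-1})$, and $S^V_A(1)=O(z^{-2})$ by the string equation. If $\delta\in H^2(V)$, the divisor equation and topological recursion give
$$\big(\delta+(\delta\cdot A)z\big)S^V_A=\sum_{A_1+A_2=A}S^V_{A_1}\circ(\delta\star_{A_2}). \tag{2.1.1}$$
Here $\star_A$ is the part of the small quantum product contributed by the class $A$, so $\star_0$ is the cup product.

**Lemma 2.1.1.** *If $c_1(V)$ is nef, each $\star_A$ takes integral classes to integral classes.*

*Proof.* Fix a Kähler form. No holomorphic sphere in $V$ has negative Chern number. By Gromov compactness, the same holds for spheres of area at most that of $A$, for all almost complex structures sufficiently close to the given one. This is the property through which semipositivity enters the pseudocycle construction of three-point invariants [MS, Sections 6.4, 6.7, 7.1]. That construction, applied to generic domain-dependent almost complex structures in such a neighbourhood, exhibits the invariants as intersection numbers, hence as integers. They agree with the algebraic invariants [LT, Sie]. ∎

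**Lemma 2.1.2.** *For the Fano manifold $M$, the operator $(d_\beta!)^{2n+1}S_\beta$ is integral.*

*Proof.* Set $z=1$ and $\delta=c$ in (2.1.1), and write $d=d_\beta$. Then
$$(d+\mathrm{ad}_c)S_\beta=\sum_{\beta_1\ne\beta}S_{\beta_1}\circ(c\star_{\beta-\beta_1}),$$
where $\mathrm{ad}_c(X)=cX-Xc$. Since $\mathrm{ad}_c^{2n+1}=0$, the operator $d^{2n+1}(d+\mathrm{ad}_c)^{-1}$ is integral. Now use Lemma 2.1.1 and induction on $d$. ∎

For a subring $R\subset\mathbb Q$, we write $R[[q]]$ for the ring of formal sums $\sum r_\beta q^\beta$ over effective classes of $M$. Only finitely many such classes have a given $d_\beta$. Let $\theta$ be the derivation $\theta(q^\beta)=d_\beta q^\beta$.

### 2.2. The geometry

Let $\pi:P\to M$ be the $\mathbb P^1$-bundle which compactifies the total space of $K_M$. It has two disjoint sections, $i_0:M_0\to P$ and $i_\infty:M_\infty\to P$, with normal bundles $K_M$ and $K_M^{-1}$. Write $\eta=[M_0]$ and $\xi=[M_\infty]$. Then
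$$\eta=\xi-\pi^*c,\qquad \xi\eta=0,\qquad c_1(P)=2\xi,\qquad \eta\, i_{0*}(a)=-i_{0*}(ca). \tag{2.2.1}$$
Moreover, $\ker(i_\infty^*)$ is the image of $i_{0*}$, and $\pi_*i_{0*}=\mathrm{id}$.

Denote by $(\beta,m)$ the class $i_{0*}\beta+m[\text{fibre}]$. Its intersection numbers with $\xi$ and $\eta$ are $m$ and $m-d_\beta$. Since $M_\infty$ has ample normal bundle, $\xi$ is nef. So effective classes have $m\ge0$, and Lemma 2.1.1 applies to $P$. An irreducible curve with $m=0$ is disjoint from $M_\infty$. Because $K_M$ is negative, it must then lie in $M_0$.

We use Novikov variables $Q^\beta T^m$ for $P$, where $Q^\beta$ has weight $0$ and $T$ has weight $2$. Set $S^P=\sum Q^\beta T^mS^P_{(\beta,m)}$. The last observation implies that
$$i_\infty^*S^P|_{T=0}=i_\infty^*. \tag{2.2.2}$$

### 2.3. The mirror identity

For $d,m\ge0$, let
$$F_{d,m}=\frac{1}{\prod_{k=1}^m(\xi+kz)}\cdot\frac{\prod_{k\le0}(\eta+kz)}{\prod_{k\le m-d}(\eta+kz)} .$$
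Write the big $J$-function of $M$ as $\sum_\beta y^\beta J_\beta(\tau,z)=z+\tau+O(z^{-1})$. Brown's theorem [Bro] (see also [IK]), in the case of $P$, says that the family
$$\sum_{\beta,m}y^\beta t^m\,F_{d_\beta,m}\,\pi^*J_\beta(\tau,z) \tag{2.3.1}$$
lies on Givental's Lagrangian cone for $P$, with Novikov variables $y^\beta t^m$. (We suppress the customary sign change of $z$.) We use it together with the following standard properties of the cone [Giv, CG]. Let $\sigma\in H^2(P)$ have coefficients in the maximal ideal of the Novikov ring, and put
$$S_\sigma=e^{\sigma/z}\sum_{\beta,m} y^\beta t^m e^{\sigma\cdot(\beta,m)}S^P_{(\beta,m)} .$$
Then $zS_\sigma(1)$ is the only point of the cone of the form $z+\sigma+O(z^{-1})$. The tangent space at that point is the image under $S_\sigma$ of $H^*(P)[z]$, completed in the Novikov variables.

We substitute $y^\beta=(-1)^{d_\beta}q^\beta$, and define
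$$I(\alpha)=\sum_{\beta,m}(-1)^{d_\beta}q^\beta t^mF_{d_\beta,m}\,\pi^*S_\beta(\alpha),$$
$$g=\sum_{d_\beta\ge2}(d_\beta-1)!\,\langle\mathrm{pt}\,\psi^{d_\beta-2}\rangle_\beta\,q^\beta,\qquad h=e^g .$$
From now on, the two sets of variables are related by
$$Q^\beta=(-1)^{d_\beta}q^\beta h^{d_\beta},\qquad T=t/h . \tag{2.3.2}$$

**Proposition 2.3.1.** *For each homogeneous $\alpha\in H^*(M)$ there is a unique $b_\alpha\in H^*(P)[z,T][[Q]]$, of the same weight as $\alpha$, such that*
$$I(\alpha)=e^{-g\eta/z}\,S^P(b_\alpha). \tag{2.3.3}$$
*One has $b_1=1$, and $b_\alpha\equiv\pi^*\alpha$ modulo the $Q^\beta$ with $\beta\neq0$.*

*Proof.* At $\tau=0$, the value of (2.3.1) is $zI(1)$, and its derivative in direction $\alpha$ is $I(\alpha)$. In $I(1)$, the coefficient of $q^\beta t^m$ has weight $-2m$, so the terms with $m>0$ are $O(z^{-2})$. For $m=0$ and $d=d_\beta>0$, we have $F_{d,0}=\eta\prod_{k=1}^{d-1}(\eta-kz)$. The $H^0$-component of $S_\beta(1)$ is $z^{-d}\langle\mathrm{pt}\,\psi^{d-2}\rangle_\beta$, understood to be zero for $d=1$. Hence
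$$I(1)=1-g\eta/z+O(z^{-2}).$$
Apply the properties of the cone with $\sigma=-g\eta$. Since $e^{\sigma\cdot(\beta,m)}=h^{d_\beta-m}$, we have $S_\sigma=e^{-g\eta/z}S^P$. This gives (2.3.3), with $b_1=1$. The operator $S_\sigma$ is invertible and of weight $0$. So $b_\alpha$ is unique and homogeneous, and therefore polynomial in $T$.

Modulo $Q$, we have $I(\alpha)=\pi^*\alpha+O(z^{-1})$ and $S^P=\mathrm{id}+O(z^{-1})$. As $b_\alpha$ is polynomial in $z$, the last claim follows. ∎

A priori, both the change of variables (2.3.2) and the classes $b_\alpha$ have uncontrolled denominators. The next section removes that problem.

## 3. Tangency constraints

We now look at (2.3.3) from the divisor $M_\infty$, one contact order at a time. Only orders up to $n$ will be needed. The resulting denominators involve only primes up to $n$, however large $\beta$ is.

### 3.1. Curves meeting the divisor

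For $m\ge0$ and $b\in H^*(P)[z,T][[Q]]$, define
$$E_m(b)=\prod_{k=1}^m(c+kz)\cdot\big(\text{coefficient of $T^m$ in }i_\infty^*S^P(b)\big). \tag{3.1.1}$$
This takes values in $H^*(M)[z^{\pm1}][[Q]]$, and is linear over $\mathbb Q[z][[Q]]$. For $b\in H^*(P)$, it counts curves with intersection number $m$ with $M_\infty$, having a marked point on that divisor. The prefactor is the equivariant Euler class of the space of normal $m$-jets at the marked point. Thus $E_m$ plays the role of the thimble maps with tangency constraints in [PS1]. That interpretation is only motivation, and the proofs use (3.1.1) directly.

Let $\nabla=zT\partial_T+\xi\star$ be the quantum connection of $P$ in the direction of the divisor, with $Q$ held fixed.

**Lemma 3.1.1.**

*(i) $E_m\circ\nabla=(c+mz)E_m$.*

*(ii) If $b\in H^*(P)$ is integral, $E_m(b)$ has coefficients in $\mathbb Z[1/m!]$.*

*(iii) For the classes from Proposition 2.3.1,*
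$$E_m(b_\alpha)=\sum_{d_\beta\le m}Q^\beta\,\frac{(h/z)^{m-d_\beta}}{(m-d_\beta)!}\,S_\beta(\alpha). \tag{3.1.2}$$

*Proof.* (i) Equation (2.1.1) for $\delta=\xi$ says that $S^P\circ\nabla=(zT\partial_T+\xi)\circ S^P$. Restrict to $M_\infty$, where $\xi$ becomes $c$.

(ii) Let $X_m$ be the coefficient of $T^m$ in $i_\infty^*S^P|_{H^*(P)}$, at $z=1$. By (2.2.2), $X_0=i_\infty^*$. Write $\xi\star=\sum_m T^mB_m$. The $B_m$ are integral by Lemma 2.1.1. By the divisor equation, $B_0$ is cup product with $\xi$. Now (2.1.1) gives
$$mX_m+cX_m-X_mB_0=\sum_{m'<m}X_{m'}B_{m-m'} .$$
The operator applied to $X_m$ on the left is $m$ plus an integral nilpotent operator, so it is invertible over $\mathbb Z[1/m]$. Induction proves the claim for $z=1$, and homogeneity restores $z$.

(iii) On $M_\infty$ we have $\eta=0$. So $F_{d,m}$ restricts to zero if $m<d$, and otherwise to
$$\Big((m-d)!\,z^{m-d}\prod_{k=1}^m(c+kz)\Big)^{-1}.$$
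By (2.3.2), $(-1)^{d_\beta}q^\beta t^m=Q^\beta T^mh^{m-d_\beta}$. Insert both facts into the restriction of (2.3.3). ∎

### 3.2. Contact order one

**Proposition 3.2.1.** *Inside $\mathbb Q[[q]]$, one has $\mathbb Z[[Q]]=\mathbb Z[[q]]$, and $h$ is a unit in that ring.*

*Proof.* Take $\alpha=1$ and $m=1$ in (3.1.2). If $d_\beta=1$, then $S_\beta(1)$ has weight $-1$ and is $O(z^{-2})$, so its $H^0$-component vanishes. Hence the $H^0$-component of $E_1(1)$ is $h/z$. By Lemma 3.1.1(ii), $h\in\mathbb Z[[Q]]$. Its constant term is $1$, so it is a unit.

It follows that $q^\beta=(-1)^{d_\beta}Q^\beta h^{-d_\beta}$ lies in $\mathbb Z[[Q]]$, and equals $\pm Q^\beta$ up to terms of higher degree. Such a substitution can be inverted over $\mathbb Z$, degree by degree. ∎

Explicitly, the proof shows that $h=\sum_\beta\langle\mathrm{pt}\rangle^P_{(\beta,1)}Q^\beta$. The same argument works with $\mathbb Z$ replaced by any subring of $\mathbb Q$, so we need not distinguish between $q$ and $Q$ when discussing integrality.

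### 3.3. The lowest energy part

**Lemma 3.3.1.** *Let $b\in H^*(P)[z,T][[Q]]$ be homogeneous of weight at most $n$. Then it can be written uniquely as*
$$b=\sum_{k=0}^n\nabla^k(\pi^*e_k),\qquad e_k\in H^*(M)[z][[Q]], \tag{3.3.1}$$
*with homogeneous $e_k$. Moreover, $b|_{T=0}=\sum_k\xi^k\pi^*e_k$.*

*Proof.* Modulo $Q$, only multiples of the fibre contribute to the quantum product. They give the usual formulae for a $\mathbb P^1$-bundle:
$$\xi\star\pi^*e=\xi\,\pi^*e,\qquad \xi\star(\xi\,\pi^*e)=\xi\,\pi^*(ce)+T\pi^*e .$$
Filter $H^*(P)[z,T]$ by giving $T^j\xi^\epsilon\pi^*e$ the level $2j+\epsilon$, where $\epsilon\in\{0,1\}$. Modulo $Q$, the element $\nabla^{2j+\epsilon}(\pi^*e)$ equals $T^j\xi^\epsilon\pi^*e$ plus terms of lower level. So $(e_k)_{k\geq 0}\mapsto\sum\nabla^k(\pi^*e_k)$ is an isomorphism modulo $Q$, between finite-dimensional spaces in each weight. It is therefore an isomorphism over $\mathbb Q[[Q]]$.

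Since $\nabla$ raises weight by $1$, only $k\le n$ can occur. The last statement holds because $\nabla$ reduces to cup product with $\xi$ modulo $T$. ∎

The following is the core of the argument.

**Theorem 3.3.2.** *If $\alpha$ is integral, $b_\alpha|_{T=0}$ has coefficients in $\mathbb Z[1/n!]$.*

*Proof.* Write $b_\alpha$ as in (3.3.1), and set $z=1$. By homogeneity, this loses no information. Lemma 3.1.1(i) gives
$$\sum_{k=0}^n(c+m)^kE_m(\pi^*e_k)=E_m(b_\alpha),\qquad m=0,\dots,n. \tag{3.3.2}$$
We regard this as a square linear system for $(e_0,\dots,e_n)$, over the Novikov ring. Put $R=\mathbb Z[1/n!]$.

The matrix of the system is defined over $R[[Q]]$, by Lemma 3.1.1(ii). So is the right hand side. Indeed, in (3.1.2) only classes with $d_\beta\le n$ occur, and Lemma 2.1.2 applies to those. The factorials there are units in $R$, and $h$ is integral by Proposition 3.2.1.

It remains to invert the matrix modulo $Q$. Since $b_e\equiv\pi^*e$ for every $e\in H^*(M)$, equation (3.1.2) shows that $E_m(\pi^*e)\equiv e/m!$. The reduced matrix is therefore
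$$\big((c+m)^k/m!\big)_{0\le m,k\le n}.$$
Its entries lie in the commutative ring generated over $R$ by $c$. Up to the factors $1/m!$, it is a Vandermonde matrix, and its determinant is
$$\prod_{m<m'}(m'-m)\Big/\prod_m m!=1 .$$
Hence the system is invertible over $R[[Q]]$. All $e_k$ have coefficients in $R$, and Lemma 3.3.1 completes the proof. ∎

## 4. Denominators

Having obtained integrality from $M_\infty$, we turn to the other section $M_0$. There, the mirror identity contains the regularized operator $\hat S$.

### 4.1. A triangular connection

Consider the following operators on $H^*(P)$, with coefficients in $\mathbb Q[[q]]$:
$$Y=e^{-g\eta/z}\,S^P|_{T=0},\qquad A=(1+\theta g)\,(\eta\star)|_{T=0}.$$
Since $\theta g=\theta h/h$, Proposition 3.2.1 and Lemma 2.1.1 show that $A$ is defined over $\mathbb Z[[q]]$. The curve classes involved have Chern number zero. So $A$ raises weight by exactly $1$, and
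$$Y=\mathrm{id}+\sum_{k\ge1}z^{-k}Y_k,$$
where $Y_k$ raises weight by $k$ and has no constant term in $q$.

**Lemma 4.1.1.** *One has $z\,\theta Y=\eta Y-YA$. Moreover, the $q^\beta$-coefficient of $Y_k$ becomes integral after multiplication by $\ell_{d_\beta}^k$.*

*Proof.* Write $S^0=S^P|_{T=0}$, and let $\theta_Q$ be the derivation $Q^\beta\mapsto d_\beta Q^\beta$. By (2.3.2), $\theta=(1+\theta g)\theta_Q$. Equation (2.1.1) for $\delta=\eta$ says that $z\theta_QS^0=\eta S^0-S^0\circ(\eta\star)$. Therefore,
$$z\,\theta Y=-(\theta g)\,\eta Y+(1+\theta g)\big(\eta Y-Y\circ(\eta\star)\big)=\eta Y-YA .$$
Comparing powers of $z$ gives
$$\theta Y_{k+1}=\eta Y_k-Y_kA,\qquad Y_0=\mathrm{id}.$$
Each step of this recursion divides the $q^\beta$-coefficient by $d_\beta$, and involves only coefficients of degree at most $d_\beta$. The bound follows by induction on $k$. ∎

**Proposition 4.1.2.** *For each homogeneous integral class $\alpha$, there is a class $f_\alpha\in H^*(M)[z][[q]]$ with coefficients in $\mathbb Z[1/n!]$, such that*
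$$i_{0*}\hat S(\alpha)=Y(i_{0*}f_\alpha). \tag{4.1.1}$$
*For $\alpha=1$ one has $f_1=1+\theta g$, which has coefficients in $\mathbb Z$.*

*Proof.* By (2.2.1) and the formula for $F_{d,0}$,
$$I(\alpha)|_{t=0}=\pi^*\alpha-i_{0*}\sum_{\beta\ne0}q^\beta\prod_{k=1}^{d_\beta-1}(c+kz)\,S_\beta(\alpha).$$
Applying $\eta-z\theta$ turns this into $i_{0*}\hat S(\alpha)$. On the other hand, (2.3.3) says that $I(\alpha)|_{t=0}=Y(b)$, where $b=b_\alpha|_{T=0}$. By Lemma 4.1.1,
$$(\eta-z\theta)\,Y(b)=Y(Ab-z\theta b).$$
The class $Ab-z\theta b$ has coefficients in $\mathbb Z[1/n!]$, by Theorem 3.3.2. Since $i_\infty^*Y=i_\infty^*$ and $i_\infty^*i_{0*}=0$, it restricts to zero on $M_\infty$. So it equals $i_{0*}f_\alpha$, where $f_\alpha=\pi_*(Ab-z\theta b)$.

For $\alpha=1$ we have $b=1$, and $A(1)=(1+\theta g)\eta$. ∎

*Proof of Theorem 1.2.1.* Set $z=1$ and $d=d_\beta$. The operator $Y_k$ raises cohomological degree by $2k$. Hence, only $k\le\lfloor j/2\rfloor$ contribute to the $H^j(M)$-component of $\hat S(\alpha)$ in (4.1.1). By Lemma 4.1.1, the $H^j$-component of
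$$\prod_{k=1}^d(c+k)\,S_\beta(\alpha) \tag{4.1.2}$$
has coefficients in $\ell_d^{-\lfloor j/2\rfloor}\,\mathbb Z[1/n!]$. For $\alpha=1$, it has coefficients in $\ell_d^{-\lfloor j/2\rfloor}\,\mathbb Z$.

To get $d!\,S_\beta(\alpha)$, we multiply (4.1.2) by $\prod_{k=1}^d(1+c/k)^{-1}$. The coefficient of $c^i$ in that product lies in $\ell_d^{-i}\mathbb Z$. So the same bounds hold for $d!\,S_\beta(\alpha)$.

Finally, pair with $\alpha'$. For dimension reasons, at most one power of $\psi$ contributes to (1.1.1). This gives the first part of (1.2.1). The second part is the case $\alpha=1$, by the string equation. ∎

### 4.2. Consequences

*Proof of Corollary 1.2.2.* We first bound denominators. Use Theorem 1.2.1 for primes greater than $n$, and Lemma 2.1.2 for the remaining ones. Together, they show that
$$\ell_N^{\,n}\,(n!)^{2nN}$$
is a common denominator for all the $d_\beta!\,S_\beta$ with $d_\beta\le N$. Since $\ell_N\le3^N$, this grows at most exponentially. Because $c$ is ample, an effective class $\beta$ has norm $O(d_\beta)$. So the numbers $\chi(\beta)$ also contribute at most exponentially growing denominators.

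Next, let $C(x)=\sum_\beta\chi(\beta)x^{d_\beta}(c\star_\beta)$, which is a polynomial in $x$. By (2.1.1),
$$x\,\partial_xS_\chi=S_\chi C(x)-cS_\chi. \tag{4.2.1}$$
Hence each entry of $S_\chi$ satisfies a linear differential equation over $\overline{\mathbb Q}(x)$.

It remains to bound the size of the coefficients. Fix a complex embedding of $\overline{\mathbb Q}$. The system (4.2.1) has a simple pole at $0$ and no other finite singularity, so $S_\chi$ is entire. Let $\mu$ be the operator which multiplies a class by its weight. Homogeneity gives $C(x)=x\cdot x^{-\mu}C(1)x^{\mu}$. Therefore $U=S_\chi x^{-\mu}$ satisfies
$$\partial_xU=U\big(C(1)-\mu/x\big)-cU/x .$$
The coefficients of this system are bounded for $|x|\ge1$. It follows that $S_\chi$ has exponential type. Cauchy's estimates bound its $d$-th Taylor coefficient by $K^{d+1}/d!$, for some $K$. This holds for every embedding, which covers the conjugates. ∎

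*Proof of Corollary 1.2.3.* Under $q^\beta\mapsto x^{d_\beta}$, the series $h$ becomes $\exp(\sum_da_dx^d/d)$. By Proposition 3.2.1, this lies in $1+x\mathbb Z[[x]]$. It can therefore be written as $\prod_{i\ge1}(1-x^i)^{-u_i}$ with $u_i\in\mathbb Z$. Taking logarithms gives
$$a_d=\sum_{i\mid d}i\,u_i .$$
This is an integer. Every divisor of $mp^k$ which does not divide $mp^{k-1}$ is a multiple of $p^k$, and the congruence follows. ∎

## 5. The mirror map

Theorem 1.2.1 bounds the denominators of $I_1$, but that is not enough to control its exponential. For this, we identify the first two terms of (4.1.1) and use the multiple cover formula.

### 5.1. Multiple covers

Recall that a closed symplectic manifold $V$ of real dimension $2N$ is *semipositive* if no spherical class of positive area has Chern number in $[3-N,-1]$. We need the case of one insertion in the following theorem, which was conjectured by Klemm and Pandharipande [KP].

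**Theorem 5.1.1** (Ionel–Parker [IP, Theorem 9.2])**.** *Let $V$ be closed and semipositive, of real dimension at least $6$, and let $\phi$ be an integral cohomology class. For nonzero classes $B$ with $c_1(V)\cdot B=0$, define $n_B(\phi)$ by*
$$\sum_B\langle\phi\rangle_B\,Q^B=\sum_Bn_B(\phi)\sum_{k\ge1}k^{-2}Q^{kB}.$$
*Then all $n_B(\phi)$ are integers.*

Fix $\gamma\in H_2(M;\mathbb Z)$, with Poincaré dual $\gamma^\vee$. For $\beta\neq 0$, set $N_\beta=\langle\pi^*\gamma^\vee\rangle^P_{(\beta,0)}$, and define $n_\beta$ by
$$\sum_\beta N_\beta Q^\beta=\sum_\beta n_\beta\sum_{k\ge1}k^{-2}Q^{k\beta}. \tag{5.1.1}$$

**Lemma 5.1.2.** *The $n_\beta$ are integers.*

*Proof.* The manifold $P$ need not be semipositive in the sense just stated, so we pass to branched covers. For large $l$, the linear system $|l\xi|$ has no base points. Indeed, it contains $lM_\infty$, and it restricts onto the complete system $|{-lK_M}|$ on $M_\infty$. Fix such an $l\ge n+1$.

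For $s\in\{2,3\}$, choose a general member of $|sl\xi|$. It is smooth, and it is disjoint from $M_0$ because $\mathcal O(M_\infty)$ is trivial there. Let $\rho:V\to P$ be the cyclic $s$-fold cover branched along it. Then
$$c_1(V)=\big(2-(s-1)l\big)\rho^*\xi .$$
All Chern numbers of $V$ are multiples of $(s-1)l-2\ge n-1$. Since $V$ has complex dimension $n+1$, it is semipositive.

Curves in $V$ with Chern number zero lie in $\rho^{-1}(M_0)$. As $M$ is simply connected, this preimage consists of $s$ disjoint copies of $M_0$, near which $\rho$ is étale. Hence
$$\sum_{\rho_*B=(\beta,0)}\langle\rho^*\pi^*\gamma^\vee\rangle^V_B=sN_\beta .$$
The formula in Theorem 5.1.1 is compatible with pushing forward curve classes. So $s\,n_\beta$ is a finite sum of integers $n_B(\rho^*\pi^*\gamma^\vee)$. Both $2n_\beta$ and $3n_\beta$ are integers, and hence so is $n_\beta$. ∎

### 5.2. A product formula

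**Proposition 5.2.1.** *In the variables (2.3.2),*
$$\exp\big(\langle I_1,\gamma\rangle/I_0\big)=h^{c\cdot\gamma}\prod_{\beta\ne0}(1-Q^\beta)^{d_\beta n_\beta}. \tag{5.2.1}$$

*Proof.* For $\alpha=1$, equation (4.1.1) reads
$$i_{0*}\hat S(1)=(1+\theta g)\,e^{-g\eta/z}\,S^P(\eta)|_{T=0}.$$
The $z^0$-term gives $I_0=1+\theta g$. Now pair the $z^{-1}$-term with $\pi^*\gamma^\vee$. On the left, we get $\langle I_1,\gamma\rangle$. On the right, after dividing by $I_0$, there are two contributions. The exponential contributes $-g\eta^2=g\,i_{0*}c$, whose pairing is $(c\cdot\gamma)g$. By the divisor equation, $S^P$ contributes
$$\sum_{\beta\ne0}Q^\beta\langle\eta,\pi^*\gamma^\vee\rangle^P_{(\beta,0)}=-\sum_{\beta\ne0}d_\beta N_\beta Q^\beta .$$
Using (5.1.1), we conclude that
$$\frac{\langle I_1,\gamma\rangle}{I_0}=(c\cdot\gamma)\,g-\sum_{\beta\ne0}d_\beta n_\beta\sum_{k\ge1}\frac{Q^{k\beta}}{k}.$$
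Exponentiating gives (5.2.1). ∎

*Proof of Theorem 1.2.4.* Both $c\cdot\gamma$ and all the $d_\beta$ are multiples of $r$. By Lemma 5.1.2, the exponents in (5.2.1) remain integers after division by $r$. By Proposition 3.2.1, $h$ and all the $1-Q^\beta$ are units in $\mathbb Z[[q]]$. ∎

**Example 5.2.2.** Take $M=\mathbb P^2$, with $\gamma$ the class of a line, and write $q,Q$ for the corresponding variables. Then $g=2q+15q^2+\cdots$ and $Q=-qh^3$. This gives $h=1-2Q+5Q^2+\cdots$, the familiar series of open invariants of local $\mathbb P^2$. Since $n_\gamma=3$, formula (5.2.1) begins with
$$h^3(1-Q)^9=1+15q+\cdots,$$
in agreement with the mirror map of the plane cubic.

## References

[And] Y. André. Séries Gevrey de type arithmétique, I. *Ann. of Math.* 151 (2000).

[BPS] S. Bai, D. Pomerleano, P. Seidel. P-adic Gamma classes and overconvergent Frobenius structures for quantum connections. Preprint, 2025.

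[Bro] J. Brown. Gromov–Witten invariants of toric fibrations. *Int. Math. Res. Not.* (2014).

[CCGGK] T. Coates, A. Corti, S. Galkin, V. Golyshev, A. Kasprzyk. Mirror symmetry and Fano manifolds. In *European Congress of Mathematics (Kraków, 2012)*.

[CG] T. Coates, A. Givental. Quantum Riemann–Roch, Lefschetz and Serre. *Ann. of Math.* 165 (2007).

[Che] Z. Chen. On the exponential type conjecture. Preprint, 2024.

[CLT] K. Chan, S.-C. Lau, H.-H. Tseng. Enumerative meaning of mirror maps for toric Calabi–Yau manifolds. *Adv. Math.* 244 (2013).

[Del] É. Delaygue. A criterion for the integrality of the Taylor coefficients of mirror maps in several variables. *Adv. Math.* 234 (2013).

[GHHPS] S. Ganatra, A. Hanlon, J. Hicks, D. Pomerleano, N. Sheridan. Integrality of mirror maps and arithmetic homological mirror symmetry for Greene–Plesser mirrors. Preprint, 2023.

[Giv] A. Givental. Symplectic geometry of Frobenius structures. In *Frobenius manifolds*, Vieweg, 2004.

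[GP] S. Ganatra, D. Pomerleano. Symplectic cohomology rings of affine varieties in the topological limit. *Geom. Funct. Anal.* 30 (2020).

[IK] H. Iritani, Y. Koto. Quantum cohomology of projective bundles. Preprint, 2023.

[IMM] H. Iritani, E. Mann, T. Mignon. Quantum Serre theorem as a duality between quantum D-modules. *Int. Math. Res. Not.* (2016).

[IP] E.-N. Ionel, T. Parker. The Gopakumar–Vafa formula for symplectic manifolds. *Ann. of Math.* 187 (2018).

[Joh] S. Johnston. Quantum periods, toric degenerations and intrinsic mirror symmetry. Preprint, 2025.

[KP] A. Klemm, R. Pandharipande. Enumerative geometry of Calabi–Yau 4-folds. *Comm. Math. Phys.* 281 (2008).

[KR] C. Krattenthaler, T. Rivoal. On the integrality of the Taylor coefficients of mirror maps. *Duke Math. J.* 151 (2010).

[LT] J. Li, G. Tian. Comparison of algebraic and symplectic Gromov–Witten invariants. *Asian J. Math.* 3 (1999).

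[LY] B. Lian, S.-T. Yau. Mirror maps, modular relations and hypergeometric series I. Preprint, 1995.

[Man] T. Mandel. Fano mirror periods from the Frobenius structure conjecture. Preprint, 2019.

[MS] D. McDuff, D. Salamon. *J-holomorphic curves and symplectic topology*, 2nd edition. Amer. Math. Soc., 2012.

[PS1] D. Pomerleano, P. Seidel. Symplectic cohomology relative to a smooth anticanonical divisor. arXiv:2408.09039.

[PS2] D. Pomerleano, P. Seidel. The quantum connection, Fourier–Laplace transform, and families of $A_\infty$-categories. Preprint, 2023.

[PS3] D. Pomerleano, P. Seidel. The quantum connection and its mod $p$ reduction. arXiv:2606.28256.

[Shi] A. Shidlovskii. *Transcendental numbers*. De Gruyter, 1989.

[Sie] B. Siebert. Algebraic and symplectic Gromov–Witten invariants coincide. *Ann. Inst. Fourier* 49 (1999).

[Sti] J. Stienstra. Mahler measure variations, Eisenstein series and instanton expansions. In *Mirror symmetry V*, Amer. Math. Soc., 2006.

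[Ton] D. Tonkonog. String topology with gravitational descendants, and periods of Landau–Ginzburg potentials. Preprint, 2018.

[You] F. You. The proper Landau–Ginzburg potential, intrinsic mirror symmetry and the relative mirror map. *Comm. Math. Phys.* 405 (2024).
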